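\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{thm}[defin]{Theorem}
\newtheorem{lem}[defin]{Lemma}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{cor}[defin]{Corollary}
\numberwithin{equation}{section}

\newcommand{\NAmu}{\bm{\check{\mu}}_{\mathrm{NA}}}
\newcommand{\nH}{\mathcal{H}_{\mathrm{NA}}}
\newcommand{\DHm}{\mathrm{DH}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\nvol}{\widehat{\operatorname{vol}}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}

\title[Non-archimedean $\mu$-entropy and the minimal model program]{Perelman's monotonicity formula for the minimal model program -- non-archimedean $\mu$-entropy under change of polarization}
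\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Inoue's non-archimedean $\mu$-entropy satisfies Perelman's monotonicity formula, with the minimal model program with scaling in place of the Ricci flow. For every polarized klt variety, the shrinking, steady and expanding entropies, optimized over test configurations, increase along the program and across all its divisorial contractions and flips. The increase is strict except on Fano, Calabi--Yau and canonically polarized models which evolve by scaling.

We also compute the limits. The entropy converges to Li's normalized volume at small scales, to Sun--Zhang's weighted volume at singular times, and to the entropy of the canonical model at infinite time in the general type case. A no local collapsing theorem follows: Perelman's entropy of any K\"ahler metric on a projective manifold bounds the local volumes of all later models.

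The main tool is an inequality of Brunn--Minkowski type for two filtrations which live on different polarizations and have the same moment measure.
\end{abstract}

\maketitle
\tableofcontents

\section{Main results}

Inoue \cite{Ino1, Ino2} attached to test configurations an invariant which arises as the limit of Perelman's $W$-entropy along geodesic rays, and proposed to find optimal degenerations by optimizing it. His theory keeps the polarization $L$ fixed. Perelman's functional \cite{Per}, however, was made for the Ricci flow, which moves the polarization along $L+tK_X$ and follows the minimal model program with scaling \cite{ST}. In this article we show that the algebraic invariant is itself monotone along that program.

The article has three parts. In section 2 we express the $\mu$-entropy by volumes of divisors, so that it makes sense for every big class. Section 3 contains the main inequality and the monotonicity. In section 4 we determine the limits of the entropy. A toric illustration is given in the Appendix.

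We work over $\mathbb{C}$. Throughout, $X$ is a projective klt variety of dimension $n\ge 2$ with log discrepancy $A_X$. A \textit{divisorial valuation} is either trivial or of the form $c\cdot\ord_E$, with $c>0$ real and $E$ a prime divisor over $X$. We use the same letter for a class and its pull-backs.

\subsection{Perelman's entropies of a polarized variety}

Let $L$ be an ample $\mathbb{Q}$-line bundle and $\nH(X,L)$ the set of non-archimedean metrics given by test configurations. The Duistermaat--Heckman measure $\DHm_\varphi$ of $\varphi\in\nH(X,L)$ is normalized to have mass $(L^n)/n!$. For a normal test configuration we put
\[ \mathsf{H}(\varphi_{(\mathcal{X},\cL)}) := (K^{\log}_{\bar{\mathcal{X}}/\mathbb{P}^1}\cdot\bar{\cL}^{n})/n!. \]
For $r\in\mathbb{Q}$, let $\varphi\wedge r\in\nH(X,L)$ be the largest psh metric below $\min\{\varphi,r\}$. With $Z(\varphi):=\int e^{-u}\DHm_\varphi(du)$, we set
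\begin{equation}\label{FN test}
F(\varphi):=\frac{\int_\R \mathsf{H}(\varphi\wedge r-r)\,e^{-r}dr}{Z(\varphi)},\qquad
N(\varphi):=\frac{\int_\R ue^{-u}\DHm_\varphi(du)}{Z(\varphi)}+\log Z(\varphi),
\end{equation}
where the first integrand is extended to real $r$ by continuity. By the tomographic formulae of \cite[sections 3.4.1 and 4.2.5]{Ino2}, the numerator of $F$ is Inoue's $\int A_X\int e^{-u}\mathcal{D}_\varphi+E^{K_X}_{\exp}(\varphi)$. His non-archimedean $\mu$-entropy is therefore
\[ \NAmu^\lambda=-2\pi F+\lambda(n-N). \]
The functional $F$ corresponds to Perelman's energy, and $N$ to the Nash entropy. For $\tau>0$ we define the \textit{shrinking, steady and expanding entropies}
\begin{align*}
\mu(X,L,\tau)&:=\inf\nolimits_\varphi\,(\tau F+N)-n\log\tau-2n,\\
\Lambda(X,L)&:=\inf\nolimits_\varphi F,\\
\mu_+(X,L,\tau)&:=\inf\nolimits_\varphi\,(\tau F-N)+n\log\tau+2n.
\end{align*}
Up to sign and normalization, these are $\sup\NAmu^\lambda$ for $\lambda=2\pi/\tau$, $0$ and $-2\pi/\tau$, so they cover every $\lambda\in\R$. We extend them to real classes in section 2.

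The signs are those of Perelman. Suppose $X$ is smooth and $\omega\in2\pi c_1(L)$ is a K\"ahler metric with K\"ahler scalar curvature $s(\omega)$. Put
\[ \mu(\omega,\tau):=\inf_f\int_X\big(\tau(s(\omega)+|\partial f|^2)+f-2n\big)\frac{e^{-f}\omega^n}{(2\pi\tau)^n n!}, \]
the infimum being over those $f$ for which the measure has mass one. Then Inoue's inequality $\sup\NAmu^\lambda\le\bm{\check\mu}^\lambda_{\mathrm{Per}}$ from \cite{Ino1} reads
\begin{equation}\label{Inoue inequality}
\mu(\omega,\tau)\le\mu(X,L,\tau).
\end{equation}

\subsection{Monotonicity along the minimal model program}

Put $T:=\sup\{t \mid L+tK_X\text{ is big}\}\in(0,\infty]$. For $0\le t<T$, let $(X_t,L_t)$ be the ample model of $L+tK_X$. By \cite{BCHM} there is a set of \textit{singular times} in $(0,T)$, finite in each bounded interval, outside which $X_t$ is locally constant and klt. We call the other times \textit{regular}. The varieties $X_t$ are the models of the minimal model program with scaling of $L$, in which whole extremal faces are contracted at once.

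\begin{thm}[Summary of section 3]\label{main}
Let $(X,L)$ be a polarized klt variety and $\tau>0$. As functions of the regular time $t$,
\[ \mu(X_t,L_t,\tau-t)\quad(t<\tau),\qquad \Lambda(X_t,L_t),\qquad \mu_+(X_t,L_t,\tau+t) \]
have the following properties.
\begin{enumerate}
\item They are finite and non-decreasing.
\item If one of them takes the same value at two regular times $t<t'$, then respectively
\[ L_t\equiv-(\tau-t)K_{X_t},\qquad K_{X_t}\equiv0,\qquad L_t\equiv(\tau+t)K_{X_t}. \]
\item We have $t\Lambda(X,L)<n$ and
\[ \Lambda(X_t,L_t)\ge\frac{\Lambda(X,L)}{1-t\Lambda(X,L)/n}. \]
\end{enumerate}
\end{thm}

The cases in (2) are the algebraic counterparts of shrinking, steady and expanding solitons, and (3) is the integrated form of Perelman's inequality $\Lambda'\ge\Lambda^2/n$. The proof is algebraic and does not assume that an optimal degeneration exists. The analytic monotonicity would not give the theorem even before the first singular time, because (\ref{Inoue inequality}) is only an inequality.

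\subsection{Limits of the entropy and no local collapsing}

A \textit{Fano fibration} is a surjective projective morphism $f:X\to B$ with $f_*\mathcal{O}_X=\mathcal{O}_B$ and $-K_X$ relatively ample. It may be birational, or the identity. For a closed point $b\in B$ and a non-trivial divisorial valuation $v$ centered in $f^{-1}(b)$, put
\[ \ell_v(u):=\lim_{k}k^{-n}\dim\big(f_*\mathcal{O}(-kK_X)_b\big/\{\sigma \mid v(\sigma)\ge ku\}\big), \]
where $k$ is sufficiently divisible, and
\[ \Theta(f,b):=\inf_v\ e^{A_X(v)-n}\int_0^\infty\ell_v(u)e^{-u}du,\qquad\Theta(f):=\inf_b\Theta(f,b). \]
Then $e^n\Theta(f,b)$ is the \textit{weighted volume} of Sun--Zhang \cite{SZ}; see \cite[section 1.1]{Oda} for the reduction to divisorial valuations. For $f=\mathrm{id}$, optimizing the scale of $v$ gives $\Theta(\mathrm{id},x)=\nvol(x,X)/n^n$, where $\nvol$ is the normalized volume of Li \cite{Li1}.

\begin{thm}[Summary of section 4]\label{limits}
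Let $(X,L)$ be a polarized klt variety.
\begin{enumerate}
\item We have $\displaystyle\lim_{\tau\to0}\mu(X,L,\tau)=\inf_{x\in X}\log\frac{\nvol(x,X)}{n^n}$.
\item Let $0<\tau\le T$ be finite. Let $X^-$ be the model just before the time $\tau$, and $f_\tau:X^-\to B$ the Fano fibration defined by the limit of the classes $L_t$. Then
\[ \lim_{t\nearrow\tau}\mu(X_t,L_t,\tau-t)=\log\Theta(f_\tau). \]
\item If $K_X$ is big, then $\displaystyle\lim_{t\to\infty}\mu_+(X_t,L_t,\tau+t)=n-\log\frac{\vol(K_X)}{n!}$.
\end{enumerate}
\end{thm}

In \cite[section 4.3]{Ino2}, the limit $\lambda\to-\infty$ of $\NAmu^\lambda$ is related to the Calabi energy. Part (1) identifies the opposite limit $\lambda\to+\infty$ with the stability theory of singularities. Part (2) applies to divisorial contractions, flipping contractions and Mori fibre spaces alike. When $B$ is a point, it recovers the relation between $\mu$-entropy and $H$-entropy of a Fano variety \cite[section 4.3.1]{Ino2}, in the valuative form of \cite{HL}, without using finite generation.

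\begin{cor}[No local collapsing]\label{noncollapsing}
For every regular time $t>0$ and every closed point $x\in X_t$,
\[ \nvol(x,X_t)\ge n^ne^{\mu(X,L,t)}. \]
For every finite $\tau\in(0,T]$ we have $\Theta(f_\tau)\ge e^{\mu(X,L,\tau)}$. If $\tau<T$, every closed point $x$ of the model $X^+$ just after $\tau$ satisfies $\nvol(x,X^+)\ge n^n\Theta(f_\tau)$.
\end{cor}

For smooth $X$ we may replace $\mu(X,L,t)$ by $\mu(\omega,t)$, for any K\"ahler metric $\omega\in2\pi c_1(L)$. By \cite[Corollary 1.4]{XZ}, the regional fundamental group of every singularity of $X_t$ then has order at most $e^{-\mu(\omega,t)}$.

\subsection{Relation to other works}

The analytic models for our statements are \cite[sections 1--4]{Per} and, for $\mu_+$, Feldman--Ilmanen--Ni \cite{FIN}. The closest algebraic result is due to Han--Qi--Zhuang \cite{HQZ}. They show that a log canonical volume does not decrease in any minimal model program of general type, and deduce a positive lower bound for local volumes. The existence of some bound in Corollary \ref{noncollapsing} is thus known, and the new point there is that the entropy provides one. Li--Xu \cite{LX} proved that the Donaldson--Futaki invariant decreases when a minimal model program is run on a degeneration of a Fano variety, whose general fibre does not change. The degenerations attached to the minimizers of $\Theta(f,b)$ are constructed in \cite{HMQWZ}.

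Our proof borrows several ideas. Writing stability invariants as derivatives of volumes in the direction $K_X$ goes back to Dervan--Legendre \cite{DL} and Li \cite{Li2}; see also Darvas--Zhang \cite{DZ}. Fixing a divisorial measure while the polarization varies is the method of Boucksom--Jonsson \cite{BJ}, who fix the Monge--Amp\`ere measure. We fix Inoue's moment measure instead. We then apply, to each of its atoms, the one-dimensional transport proof of the Pr\'ekopa--Leindler and Borell--Brascamp--Lieb inequalities (see \cite{Gar}). Trusiani's special Fujita approximation \cite{Tru} is used once, in Proposition \ref{comparison}, to return from divisorial filtrations to test configurations.

The existence of maximizers of $\NAmu^\lambda$ and the minimax conjecture of \cite{Ino2} concern a fixed polarization, and we do not treat them here.

\section{$\mu$-entropy of divisorial filtration}

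\subsection{Partition function and moment measure}

\subsubsection{Volumes}

We use the following facts on a smooth projective variety $Y$ of dimension $n$; see \cite{Laz, BFJ, ELMNP}.
\begin{enumerate}
\item[(V1)] The volume is locally Lipschitz on $N^1(Y)_\R$ and does not decrease when an effective class is added. The function $\vol^{1/n}$ is concave on the big cone. If it is affine between two nef and big classes, they are proportional.
\item[(V2)] On the big cone, $\vol$ is $C^1$, with differential $n\langle\xi^{n-1}\rangle$ at $\xi$. For nef $H$, the number $\langle\xi^{n-1}\rangle\cdot H$ is the supremum of $P^{n-1}\cdot H$ over nef classes $P\le\xi$ on birational models of $Y$. For rational $\xi$, it is the limit of these numbers when $kP$ is the free part of $|k\xi|$ and $k=j!\to\infty$. The same holds for $\vol(\xi)$ and $P^n$.
\item[(V3)] For a prime divisor $E$ and big $\xi$, the number $\langle\xi^{n-1}\rangle\cdot E$ is the restricted volume. It vanishes if $E$ lies in the augmented base locus $\mathbf{B}_+(\xi)$. The big classes with $E\not\subset\mathbf{B}_+(\xi)$ form an open convex cone $\mathrm{Big}^E$, on which its $(n-1)$-th root is positive and concave. Adding an effective divisor whose support does not contain $E$ preserves $\mathrm{Big}^E$ and does not decrease the restricted volume.
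\end{enumerate}

\subsubsection{Divisorial filtration}

A \textit{datum} is a non-empty finite set $\{v_i\}_{i\in I}$ of distinct divisorial valuations together with a vector $a\in\R^I$. The index $0$ is reserved for the trivial valuation, and we put $a_0=+\infty$ if it does not occur. For $i\ne0$ we write $v_i=c_i\ord_{E_i}$, with all $E_i$ on one resolution $Y\to X$. The $E_i$ need not be distinct.

For a big class $L\in N^1(X)_\R$ and $u\in\R$, put
\[ \xi(u):=L-\sum_E\max\big\{0,\ (u-a_i)/c_i \ \big|\ E_i=E\big\}\,E,\qquad
V(u):=\begin{cases}\vol\xi(u)&u\le a_0,\\0&u>a_0.\end{cases} \]
For rational $L$, this $V$ is the volume function of the filtration
\[ \cF^lR_k:=\{\sigma\in R_k \mid v_i(\sigma)+ka_i\ge l\text{ for all }i\},\qquad R_k:=H^0(X,kL). \]
In particular $V$ does not depend on $Y$. By (V1), $V^{1/n}$ is concave where it is positive. Let $\nu$ be the compactly supported measure with $\nu([u,\infty))=V(u)/n!$. The \textit{partition function} is
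\begin{equation}\label{Z}
Z(L,a):=\int_\R e^{-u}\nu(du)=\frac1{n!}\int_\R\big(\vol L-V(u)\big)e^{-u}du.
\end{equation}

We now split $\nu$ into one piece for each valuation. For $i\neq0$, let $\Omega_i$ be the open set of triples $(L,a,u)$ such that $\xi(u)\in\mathrm{Big}^{E_i}$ and
\begin{equation}\label{active}
a_i<u<a_0,\qquad \frac{u-a_i}{c_i}>\frac{u-a_j}{c_j}\quad\text{for all }j\ne i\text{ with }E_j=E_i.
\end{equation}
Put
\[ h_i(L,a,u):=\frac{\langle\xi(u)^{n-1}\rangle\cdot E_i}{(n-1)!\,c_i}\quad\text{on }\Omega_i, \]
and $h_i:=0$ elsewhere. Set $\nu_i:=h_i\,du$ and, if $0\in I$, $\nu_0:=(V(a_0)/n!)\,\delta_{a_0}$.

\begin{lem}\label{basic}
\begin{enumerate}
\item We have $\nu=\sum_i\nu_i$. The function $Z$ is $C^1$ in $(L,a,c)$, and $-\partial Z/\partial a_i=Z_i:=\int e^{-u}\nu_i(du)$.
\item The set $\Omega_i$ is convex, and $h_i^{1/(n-1)}$ is concave on it.
\end{enumerate}
\end{lem}

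\begin{proof}
(1) Fix the parameters. If $u<u'$ and $\xi(u')$ is pseudoeffective, then $\xi(u)$ dominates a strict convex combination of $L$ and $\xi(u')$, so it is big. Hence $\xi(u)$ lies on the boundary of the big cone for at most one $u$. The maxima defining $\xi(u)$ have ties for finitely many $u$, as the $v_i$ are distinct. For every other $u$, the function $\vol\xi(u)$ is $C^1$ near the given parameters, by (V2). It is locally Lipschitz everywhere. Dominated convergence in (\ref{Z}) shows that $Z$ is $C^1$; the variable $a_0$ enters only as a limit of integration. Both formulae now follow from the chain rule and (V3).

(2) The inequalities (\ref{active}) define a convex set. On it, the coefficient of $E_i$ in $L-\xi(u)$ is affine in $(a,u)$, and the other coefficients are convex. So at a convex combination of two points, $\xi$ is the same combination of the two classes plus an effective divisor not containing $E_i$. We conclude by (V3).
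\end{proof}

We put $m_i:=Z_i/Z$, so that $\sum_im_i=1$. The probability measure $\sum_im_i\delta_{v_i}$ is the divisorial form of Inoue's normalized \textit{moment measure}. We write $\partial_D$ for the derivative with respect to $L$ in the direction $D$, with $a$ fixed.

\begin{defin}
For a big class $L$ and a datum, we put
\begin{gather*}
F:=\sum_im_iA_X(v_i)-\partial_{K_X}\log Z,\\
N:=\log Z+\frac1Z\int ue^{-u}\nu(du),\qquad Q:=\log Z+\sum_im_ia_i.
\end{gather*}
For $\kappa\in\R$, we define $e_\kappa(L)=e_\kappa(X,L)\in[-\infty,\infty)$ as the infimum of $F+\kappa N$ over all data.
\end{defin}

Adding a common constant to the $a_i$ does not change $m_i,F,N,Q$, so we may always normalize $Z=1$. Differentiating the identity $Z(\beta L,\beta a)=\beta^n\int e^{-\beta u}\nu(du)$ at $\beta=1$ gives
\begin{equation}\label{Euler}
\partial_L\log Z=n-N+Q.
\end{equation}
Therefore
\begin{equation}\label{tangent form}
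F+\kappa N=\sum_im_iA_X(v_i)+\kappa Q-\partial_{K_X+\kappa L}\log Z+n\kappa.
\end{equation}
Replacing $(L,v_i,a_i)$ by $(\beta L,\beta^{-1}v_i,a_i)$ multiplies $\nu$ by $\beta^n$, and so transforms
\begin{equation}\label{scaling}
(F,N)\longmapsto(\beta^{-1}F,\ N+n\log\beta).
\end{equation}

\subsubsection{Estimates}

For the datum consisting of one valuation $v$ with $a=0$, we write $Z(L,v)$ for $Z$ and $g_{L,v}(u)$ for $(\vol L-V(u))/n!$. Thus $Z(L,v)=\int_0^\infty g_{L,v}(u)e^{-u}du$.

\begin{lem}\label{estimates}
\begin{enumerate}
\item We have $\sum_im_i\log Z(L,v_i)\le Q\le N\le\log(\vol L/n!)$.
\item If $H$ is nef, then $\partial_H\log Z\ge0$. If $CL-D$ is nef with $C\ge0$, then $\partial_D\log Z\le Cn$.
\item If $L$ is ample and $v$ is non-trivial, then $g_{L,v}(u)/u^n$ is non-increasing for $u>0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Dropping all valuations but $v_i$ can only increase $V$, so $Z\ge e^{-a_i}Z(L,v_i)$. This gives the first inequality. The second holds because $\nu_i$ is supported in $[a_i,\infty)$. The third is Jensen's inequality.

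(2) The first claim follows from (\ref{Z}) and (V2), as $\xi(u)\le L$. By (\ref{Euler}) and (1) we have $\partial_L\log Z\le n$, which gives the second.

(3) By continuity we may assume $L$ rational. The density $h$ of $\nu$ is positive exactly on an interval, whose left end is $0$ by \cite[Lemma 5.13]{BHJ}. Since $h^{1/(n-1)}$ is concave there, $h(u)/u^{n-1}$ is non-increasing on $(0,\infty)$. Now integrate.
\end{proof}

\begin{prop}\label{finite}
Let $L$ be ample and $\kappa\in\R$. Then $e_\kappa(L)$ is finite. Moreover there is a constant $C$ such that $\nu$ is supported in $(-\infty,C]$ for every datum with $Z=1$ and $F+\kappa N\le e_\kappa(L)+1$.
\end{prop}

\begin{proof}
The derivative in (\ref{tangent form}) is bounded by Lemma \ref{estimates} (2). For $\kappa\le0$, finiteness follows from $A_X\ge0$ and the upper bound for $Q$.

Let $\kappa>0$. As $X$ is klt, the $\alpha$-invariant of $L$ is positive \cite{BlJ}. This means that, for some $\alpha>0$, every non-trivial $v$ satisfies $g_{L,v}(u)=\vol L/n!$ for $u\ge A_X(v)/\alpha$. By Lemma \ref{estimates} (3),
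\[ Z(L,v)\ge e^{-1}g_{L,v}(1)\ge e^{-1}\big(1+A_X(v)/\alpha\big)^{-n}\vol L/n!. \]
So $A_X(v)+\kappa\log Z(L,v)$ is bounded below, and Lemma \ref{estimates} (1) gives finiteness.

For a datum as in the statement, $N\ge e_{\kappa+1}(L)-e_\kappa(L)-1$. Since $N=\int ue^{-u}\nu$ and $\int_{u>0}ue^{-u}\nu\le\nu(\R)$, we get $\int|u|e^{-u}\nu\le C_1$ with a uniform $C_1$. The probability measure $e^{-u}\nu$ then gives mass at least $1/2$ to $[-2C_1,2C_1]$, and $\nu$ gives it mass at least $e^{-2C_1}/2$. Hence $V^{1/n}$ drops by a uniform positive amount on $[-2C_1,2C_1+1]$. Being concave where positive, it vanishes beyond a uniform constant.
\end{proof}

\subsection{Comparison with test configurations}

We use the following result of Trusiani \cite[Theorem B and its proof]{Tru}.

\begin{thm}[Trusiani]\label{Trusiani}
Let $\cL$ be a big line bundle on a smooth projective variety $\cY$ of dimension $n+1$. Let $\cY_k\to\cY$ be a log resolution of the base ideal of $|k\cL|$, with free part $kM_k$. Then $M_k^n\cdot K_{\cY_k/\cY}\to0$.
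\end{thm}

\begin{prop}\label{comparison}
For an ample $\mathbb{Q}$-line bundle $L$ and $\kappa\in\R$, we have
\[ e_\kappa(L)=\inf_{\varphi\in\nH(X,L)}\big(F(\varphi)+\kappa N(\varphi)\big). \]
\end{prop}

\begin{proof}
By Lemma \ref{basic} (1), $e_\kappa(L)$ may be computed with rational $a_i$ and $c_i$. For such a datum and $k=j!$, put
\[ \varphi_k(v):=k^{-1}\max\{l-v(\sigma) \mid l\in\mathbb{Z},\ 0\ne\sigma\in\cF^lR_k\}. \]
Then $\varphi_k\in\nH(X,L)$ for large $k$. We show that $F(\varphi_k)\to F$ and $N(\varphi_k)\to N$. This suffices: a normal test configuration with metric $\varphi$ gives the datum $(v_E,\varphi(v_E))_{E\subset\mathcal{X}_0}$, for which $\varphi_k=\varphi$ when $k$ is large \cite[sections 3.1 and 3.2]{Ino2}.

\textit{Step 1: a formula for $F$.}
By \cite[Theorem 4.6]{BHJ} there is a $\mathbb{G}_m$-equivariant projective modification $\cY\to Y\times\mathbb{P}^1$, trivial away from $0\in\mathbb{P}^1$, with $\cY$ smooth and $\cY_0=\sum b_i\mathcal{E}_i$ of simple normal crossing support, such that each valuation of the datum is attached to some $\mathcal{E}_i$. We add the valuations attached to the other components, with large rational $a_i$. This does not change $Z$ near $(L,a)$.

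Choose rational numbers $-d<r_0<\min a_i$. For $r\ge r_0$ put
\[ \cL_r:=L+\min\{r,a_0\}\mathcal{E}_0+\sum_{i\ne0}b_ia_i\mathcal{E}_i+d\,\cY_\infty. \]
For rational parameters and divisible $k$, the weight decomposition of $H^0(\cY,k\cL_r)$ is $\bigoplus_{-kd\le l\le kr}\cF^lR_k$. Hence $\vol\cL_r=(n+1)\int_{-d}^rV(u)du>0$, that is,
\begin{equation}\label{Phi}
\Phi(r):=\int\max\{r-u,0\}\,\nu(du)=(d+r)\frac{\vol L}{n!}-\frac{\vol\cL_r}{(n+1)!}.
\end{equation}
By continuity this holds for all real parameters near $(L,a)$, and $Z=\int_{r_0}^\infty\Phi(r)e^{-r}dr$.

The product $ZF$ is the derivative of $-Z$ along $(L+\varepsilon K_X,\ a_i+\varepsilon A_X(v_i))$. Along this path $\cL_r$ moves in the direction $K_X+\sum b_iA_X(v_i)\mathcal{E}_i$. This divisor differs from $\mathcal{K}:=K^{\log}_{\cY/\mathbb{P}^1}$ by the strict transform of $K_{Y/X}\times\mathbb{P}^1$ \cite[Proposition 4.11]{BHJ}. The components of that transform are covered by $\cL_r$-trivial curves, so they lie in $\mathbf{B}_+(\cL_r)$. By (V2) and (V3),
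\begin{equation}\label{ZF}
ZF=\int_{r_0}^\infty\Big(\frac{\langle\cL_r^n\rangle\cdot\mathcal{K}}{n!}-(d+r)\frac{K_X\cdot L^{n-1}}{(n-1)!}\Big)e^{-r}dr.
\end{equation}

\textit{Step 2: convergence.}
For large $k$ and $r\le r_0$ we have $\varphi_k\wedge r-r=0$. For rational $r\ge r_0$, represent $\varphi_k\wedge r+d$ by a semiample class $P_{k,r}$ on a smooth equivariant modification $\cY'\to\cY$ which is trivial away from the central fibre. The divisor $R:=K^{\log}_{\cY'/\mathbb{P}^1}-\mathcal{K}$ is vertical, and it is effective because $(\cY,\cY_0^{\mathrm{red}})$ is log canonical. We have
\begin{equation}\label{Hk}
\mathsf{H}(\varphi_k\wedge r-r)=\frac{P_{k,r}^n\cdot\mathcal{K}+P_{k,r}^n\cdot R}{n!}-(d+r)\frac{K_X\cdot L^{n-1}}{(n-1)!}.
\end{equation}

Let $kM_{k,r}$ be the free part of $|k\cL_r|$. Then $M_{k,r}\le P_{k,r}$ by the maximality of $\varphi_k\wedge r$. Also $P_{k,r}\le\cL_r$ by the negativity lemma, since $(\varphi_k\wedge r)(v_i)\le\min\{a_i,r\}$. By (V2),
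\[ P_{k,r}^{n+1}\to\vol\cL_r,\qquad P_{k,r}^n\cdot H\to\langle\cL_r^n\rangle\cdot H\quad\text{for nef }H. \]
These functions of $r$ are non-decreasing and constant for $r\ge a_0$, and their limits are continuous. The convergence is therefore uniform in $r$. By linearity it also holds for $H=\mathcal{K}$.

The number $P_{k,r}^n\cdot R/n!$ is the integral of the log discrepancy of $(\cY,\cY_0^{\mathrm{red}})$ against the Monge--Amp\`ere measure $\mathrm{MA}(\varphi_k\wedge r)$. The integrand is non-negative and vanishes at the trivial valuation. Away from that valuation, $\mathrm{MA}(\varphi_k\wedge r)\le\mathrm{MA}(\varphi_k)$ by \cite[section 3.4.1]{Ino2}. Finally, $\varphi_k+d$ is represented by $M_{k,a_0}$ on a resolution $\cY_k$ of the base ideal, and there $R\le K_{\cY_k/\cY}$. Theorem \ref{Trusiani} gives
\[ 0\le P_{k,r}^n\cdot R\le M_{k,a_0}^n\cdot K_{\cY_k/\cY}\to0. \]

Comparing (\ref{Hk}) with (\ref{ZF}), we see that the numerator of $F(\varphi_k)$ tends to $ZF$. Formula (\ref{Phi}) also holds with $\DHm_{\varphi_k}$ and $P_{k,r}^{n+1}$ in place of $\nu$ and $\vol\cL_r$. Hence $\DHm_{\varphi_k}\to\nu$ weakly, with supports in $[r_0,a_0]$. Thus $Z(\varphi_k)\to Z$ and $N(\varphi_k)\to N$.
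\end{proof}

By Proposition \ref{comparison} and (\ref{scaling}),
\begin{equation}\label{dictionary}
\mu(X,L,\tau)=e_1(L/\tau)-2n,\quad\Lambda(X,L)=e_0(L),\quad\mu_+(X,L,\tau)=e_{-1}(L/\tau)+2n.
\end{equation}
For real classes $L$ we take these formulae as the definition.

\section{Monotonicity of $\mu$-entropy}

\subsection{Brunn--Minkowski inequality for fixed moment measure}

\subsubsection{Prescribing the moment measure}

We move a filtration from one polarization to another by keeping the valuations $v_i$ and the masses $m_i$, and adjusting the constants $a_i$. The next two lemmas show that this is always possible.

\begin{lem}\label{discard}
Removing a valuation with $m_i=0$ does not change $\nu$, $F$, $N$, $Q$ or the other masses.
\end{lem}

\begin{proof}
Let $V',Z'$ belong to the smaller datum. We claim that $V'=V$. If $i=0$, this holds because $V(a_0)=0$.

Let $i\ne0$, and take $u<a_0$ with $V(u)>0$. Removing $v_i$ replaces $\xi(u)$ by $\xi(u)+\beta E_i$, where $\beta>0$ if (\ref{active}) holds and $\beta=0$ otherwise. In the first case $m_i=0$ forces $E_i\subset\mathbf{B}_+(\xi(u))$. The function $\beta\mapsto\vol(\xi(u)+\beta E_i)^{1/n}$ is then concave and non-decreasing with derivative zero at $0$, hence constant for $\beta\ge0$. So $V'(u)=V(u)$. Both functions are continuous and non-increasing on $(-\infty,a_0]$, and the claim follows.

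Now $Z'\le Z$ for all parameters, with equality at $(L,a)$. The two functions therefore have the same differential there.
\end{proof}

\begin{lem}\label{prescribe}
Let $L$ be big, let $\{v_i\}$ be distinct divisorial valuations, and let $m_i>0$ with $\sum m_i=1$. There is $a\in\R^I$ with $Z(L,a)=1$ and $Z_i(L,a)=m_i$ for all $i$.
\end{lem}

\begin{proof}
The $C^1$ function $a\mapsto\log Z(L,a)+\sum m_ia_i$ is invariant under adding a constant to $a$. Since $Z\ge e^{-a_i}Z(L,v_i)$ for each $i$, it is at least $(\min_i m_i)(\max_i a_i-\min_i a_i)-C$. It thus has a minimum, at which $Z_i/Z=m_i$. We add a constant to obtain $Z=1$.
\end{proof}

\subsubsection{The main inequality}

Put $\psi(x):=n(e^{x/n}-1)-x$. This function is convex, and positive for $x\ne0$.

\begin{thm}\label{BM}
Let $L^0,L^1$ be big classes. Let $a^0,a^1$ be data on the same valuations, with $Z(L^j,a^j)=1$ and $Z_i(L^j,a^j)=m_i>0$ for $j=0,1$. Then there are bounded random variables $u_0,u_1$, with laws $e^{-u}\nu^0$ and $e^{-u}\nu^1$, such that $\delta:=u_1-u_0$ satisfies
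\begin{align}
\partial_{L^1-L^0}\log Z(L^0,a^0)&\ge Q^1-Q^0+\Ex\,\psi(\delta),\label{BM0}\\
\partial_{L^0-L^1}\log Z(L^1,a^1)&\ge Q^0-Q^1+\Ex\,\psi(-\delta).\label{BM1}
\end{align}
\end{thm}

\begin{proof}
The probability space is $I\times(0,1)$, with the measure $m_i\,dz$ on the $i$-th interval. On that interval, let $u_j(z)$ be the quantile function of the probability measure $m_i^{-1}e^{-u}\nu_i^j$. Then $u_j$ is bounded and has law $e^{-u}\nu^j$.

For $\theta\in[0,1]$, let $L^\theta,a^\theta,u_\theta$ be the linear interpolations. We claim that
\begin{equation}\label{each atom}
Z_i(L^\theta,a^\theta)\ge m_i\int_0^1e^{-u_\theta}\big((1-\theta)e^{u_0/n}+\theta e^{u_1/n}\big)^ndz.
\end{equation}

Let $i\ne0$ and write $h^\theta:=h_i(L^\theta,a^\theta,\cdot)$. By Lemma \ref{basic} (2), each of $h^0,h^1$ is positive and continuous on an open interval and zero elsewhere. So $u_j$ is $C^1$, with $u_j'>0$ and
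\[ h^j(u_j)\,u_j'=m_ie^{u_j}\qquad(j=0,1). \]
The same lemma gives
\[ h^\theta(u_\theta)^{\frac1{n-1}}\ge(1-\theta)h^0(u_0)^{\frac1{n-1}}+\theta h^1(u_1)^{\frac1{n-1}}. \]
We also have $u_\theta'=(1-\theta)u_0'+\theta u_1'$. As $(x,y)\mapsto x^{(n-1)/n}y^{1/n}$ is concave, it follows that
\[ \big(h^\theta(u_\theta)\,u_\theta'\big)^{1/n}\ge m_i^{1/n}\big((1-\theta)e^{u_0/n}+\theta e^{u_1/n}\big). \]
The substitution $u=u_\theta(z)$ gives $Z_i(L^\theta,a^\theta)\ge\int_0^1e^{-u_\theta}h^\theta(u_\theta)u_\theta'\,dz$, and (\ref{each atom}) follows.

For $i=0$ we have $u_j\equiv a_0^j$ and $\vol\xi^j(a_0^j)=n!\,m_0e^{a_0^j}$. The class $\xi^\theta(a_0^\theta)$ dominates $(1-\theta)\xi^0(a_0^0)+\theta\xi^1(a_0^1)$, so (\ref{each atom}) follows from (V1).

Summing (\ref{each atom}) over $i$, we obtain
\[ Z(L^\theta,a^\theta)\ge\Ex\big[e^{-\theta\delta}(1-\theta+\theta e^{\delta/n})^n\big]. \]
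Both sides equal $1$ at $\theta=0$, so we may compare their derivatives there:
\[ \partial_{L^1-L^0}Z(L^0,a^0)-\sum_im_i(a_i^1-a_i^0)\ge\Ex\,\psi(\delta). \]
This is (\ref{BM0}), since $Q^j=\sum m_ia_i^j$. The derivatives at $\theta=1$ give (\ref{BM1}).
\end{proof}

\subsection{Monotonicity on the big cone}

\begin{thm}\label{monotone big}
Let $\kappa\in\R$ and $s>0$ satisfy $1+\kappa s>0$. Suppose that $L^0$ and $L^1=L^0+s(K_X+\kappa L^0)$ are big. Then $e_\kappa(L^0)\le e_\kappa(L^1)$. If $L^0,L^1$ are ample and equality holds, then $K_X+\kappa L^0\equiv0$.
\end{thm}

\begin{proof}
Take a datum for $L^1$ with $Z=1$. By Lemma \ref{discard} we may assume that all its masses are positive. Lemma \ref{prescribe} gives a datum for $L^0$ with the same valuations and masses.

Put $D:=K_X+\kappa L^0$ and $p_j:=\partial_D\log Z(L^j,a^j)$. Then $K_X+\kappa L^1=(1+\kappa s)D$. The log discrepancy terms in (\ref{tangent form}) cancel, and
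\[ (F^1+\kappa N^1)-(F^0+\kappa N^0)=\kappa(Q^1-Q^0)-(1+\kappa s)p_1+p_0. \]
Theorem \ref{BM} gives lower bounds for $sp_0$ and $-sp_1$. When we insert them, the terms in $Q^1-Q^0$ cancel as well, and we obtain the \textit{monotonicity formula}
\begin{equation}\label{formula}
(F^1+\kappa N^1)-(F^0+\kappa N^0)\ \ge\ \frac1s\,\Ex\big[\psi(\delta)+(1+\kappa s)\psi(-\delta)\big]\ \ge\ 0.
\end{equation}
This proves the inequality.

Suppose now that $L^0,L^1$ are ample and $e_\kappa(L^0)=e_\kappa(L^1)$. Take a minimizing sequence of data for $L^1$. By (\ref{formula}), the associated data for $L^0$ are minimizing too, and $\delta\to0$ in probability. Proposition \ref{finite} gives a uniform bound $u_0,u_1\le C$. Since $\vol L^j/n!=\nu^j(\R)=\Ex\,e^{u_j}$,
\[ |\vol L^1-\vol L^0|\le n!\,e^C\,\Ex\min\{1,|\delta|\}\to0. \]
So the two volumes are equal. By the inequality already proved, $e_\kappa$ is constant on the segment from $L^0$ to $L^1$, and the same argument shows that the volume is constant on it. By (V1), $L^0$ and $L^1$ are proportional. Having the same volume, they are equal, and $D\equiv0$.
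\end{proof}

\begin{prop}\label{steady}
If $L$ and $L+tK_X$ are big and $t>0$, then for every $y>0$
\[ e_0(L)\le y^2e_0(L+tK_X)+\frac nt(1-y)^2. \]
\end{prop}

\begin{proof}
Put $\beta:=y^{-2}$, $s:=\beta t$ and $\kappa:=(\beta-1)/s$. For $L^0=L$ we then have $L^1=\beta(L+tK_X)$. In (\ref{formula}) we use $N^1-N^0=\Ex\,\delta$, and find
\[ s(F^1-F^0)\ge n\,\Ex\big[e^{\delta/n}+\beta e^{-\delta/n}-1-\beta\big]\ge-n(\sqrt\beta-1)^2. \]
Thus $e_0(L)\le e_0(L^1)+(n/t)(1-y)^2$. By (\ref{scaling}), $e_0(L^1)=y^2e_0(L+tK_X)$.
\end{proof}

\subsection{Passing through contractions and flips}

\begin{prop}\label{birational}
Let $L$ be ample and $t$ a regular time. Then $e_\kappa(X,L+tK_X)=e_\kappa(X_t,L_t)$ for every $\kappa$.
\end{prop}

\begin{proof}
We may assume $t>0$. Let $J$ be an open interval of regular times around $t$, with model $X'$. On a common resolution $p:Y\to X$, $q:Y\to X'$ we have, for $t\in J$,
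\[ p^*(L+tK_X)=q^*L_t+G_t. \]
Here $G_t$ is effective and $q$-exceptional, and $\frac{d}{dt}L_t=K_{X'}$. Hence $\frac d{dt}G_t=p^*K_X-q^*K_{X'}$, which means that
\[ \frac d{dt}v(G_t)=A_{X'}(v)-A_X(v) \]
for every divisorial valuation $v$.

For rational $t$, the sections of $k(L+tK_X)$ are those of $kL_t$ multiplied by the section of $kG_t$. So the datum $(v_i,a_i)$ on $X$ and the datum $(v_i,a_i+v_i(G_t))$ on $X'$ define the same filtration. By continuity they have the same measure $\nu$ for all $t\in J$, and
\[ Z_X(L+tK_X,a)=Z_{X'}\big(L_t,(a_i+v_i(G_t))_i\big). \]
In particular they have the same $N$ and the same masses. Differentiating in $t$ gives
\[ \partial_{K_X}\log Z_X=\partial_{K_{X'}}\log Z_{X'}-\sum_im_i\big(A_{X'}(v_i)-A_X(v_i)\big). \]
So they also have the same $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The three functions are finite by Proposition \ref{finite}. By (\ref{dictionary}), (\ref{scaling}) and Proposition \ref{birational}, they are, up to additive constants,
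\[ e_1\Big(X,\frac{L+tK_X}{\tau-t}\Big),\qquad e_0(X,L+tK_X),\qquad e_{-1}\Big(X,\frac{L+tK_X}{\tau+t}\Big). \]
The classes at two times $t<t'$ are related as in Theorem \ref{monotone big}, with $\kappa=1,0,-1$ and
\[ s=\frac{t'-t}{\tau-t'},\qquad s=t'-t,\qquad s=\frac{t'-t}{\tau+t'} \]
respectively. This proves (1).

In (2), the function is constant on a short interval $[t,t+\varepsilon]$ on which the model does not change. We apply the equality case of Theorem \ref{monotone big} on $X_t$.

For (3) we use Proposition \ref{steady}. For small $y$ its right hand side is less than $n/t$, so $t\Lambda(X,L)<n$. The choice $y=1-t\Lambda(X,L)/n$ then gives $y\Lambda(X,L)\le y^2\Lambda(X_t,L_t)$.
\end{proof}

\section{Limits of $\mu$-entropy}

\subsection{Localization on a Fano fibration}

Let $f:X\to B$ be a Fano fibration. Fix a very ample divisor $H_0$ on $B$ such that $-K_X+f^*H_0$ is ample, and put
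\[ M_s:=-K_X+(1+s)f^*H_0,\qquad\gamma_j:=\frac1{n!}\int_0^ju^ne^{-u}du. \]
Note that $\gamma_j\to1$ as $j\to\infty$.

\begin{lem}\label{local global}
Let $w$ be a non-trivial divisorial valuation centered in $f^{-1}(b)$, with $w(\mathfrak{m}_b)\ge1/j$. For every integer $s\ge0$ we have $g_{M_s,w}(u)\le\ell_w(u)$, with equality for $u\le s/j$. Consequently
\[ Z(M_s,w)\le\int_0^\infty\ell_w(u)e^{-u}du\le\gamma_j^{-1}Z(M_{j^2},w). \]
\end{lem}

\begin{proof}
After trivializing $H_0$ near $b$, we have an injection
\[ H^0(X,kM_s)/\{w\ge ku\}\longrightarrow f_*\mathcal{O}(-kK_X)_b/\{w\ge ku\}. \]
This gives the inequality. For $k$ large and divisible, $f_*\mathcal{O}(kM_0)$ is globally generated, by Serre vanishing and Castelnuovo--Mumford regularity. The sections of $ksH_0$ span $\mathcal{O}_{B,b}/\mathfrak{m}_b^{ks}$. If $u\le s/j$, then $\mathfrak{m}_b^{ks}$ annihilates the target, so the map is surjective.

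Letting $s\to\infty$ in Lemma \ref{estimates} (3), we see that $\ell_w(u)/u^n$ is non-increasing. Hence
\[ \gamma_j\int_0^\infty\ell_we^{-u}du\le\int_0^j\ell_we^{-u}du\le Z(M_{j^2},w).\qedhere \]
\end{proof}

A general valuation need not be centered in a closed fibre, and if it is, its value on $\mathfrak{m}_b$ may be arbitrarily small. The next lemma corrects this at a uniform cost. Its proof follows the summation argument of Xu--Zhuang \cite[Theorem 3.11]{XZ}.

\begin{lem}\label{uniform}
For every divisorial valuation $v$ and every integer $j\ge1$,
\[ A_X(v)+\log Z(M_{j^2},v)\ge n+\log\Theta(f)-\frac{n+1}j+\log\gamma_j. \]
\end{lem}

\begin{proof}
The case of the trivial valuation follows from that of $c\cdot\ord_E$ as $c\to0$. If $B$ is a point, Lemma \ref{local global} applies to $v$ itself. So let $v$ be non-trivial and $\dim B>0$.

Choose a closed point $x$ in the closure of the center of $v$, and put $b:=f(x)$. Consider the graded sequences of ideals
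\[ \mathfrak{a}_k:=\{v\ge k\},\qquad\mathfrak{b}_k:=\mathfrak{m}_b^{jk}\mathcal{O}_X,\qquad\mathfrak{c}_k:=\sum_{l=0}^k\mathfrak{a}_l\mathfrak{b}_{k-l}. \]
Let $p=k!$. Since $\mathfrak{a}_l^{p/l}\subset\mathfrak{a}_p$ for $1\le l\le k$, and likewise for $\mathfrak{b}_\bullet$, every valuation $w$ satisfies $w(\mathfrak{c}_k)\ge(k/p)\,w(\mathfrak{a}_p+\mathfrak{b}_p)$. The summation formula for multiplier ideals \cite[Theorem 0.1]{Tak} gives $\lct_x(\mathfrak{a}+\mathfrak{b})\le\lct_x\mathfrak{a}+\lct_x\mathfrak{b}$. Using $\lct_x\mathfrak{m}_x\le n$, we get
\[ k\lct\mathfrak{c}_k\le p\lct_x\mathfrak{a}_p+p\lct_x\mathfrak{b}_p\le A_X(v)+n/j. \]

The limit of the left hand side is the infimum of $A_X(w)$ over divisorial $w$ with $w(\mathfrak{c}_k)\ge k$ for all $k$ \cite{JM, BFFU}. So there is such a $w$ with $A_X(w)\le A_X(v)+(n+1)/j$. As $\mathfrak{b}_k\subset\mathfrak{c}_k$, it is centered in $f^{-1}(b)$ and $w(\mathfrak{m}_b)\ge1/j$. As $\mathfrak{a}_k\subset\mathfrak{c}_k$, we have $w(\sigma)\ge v(\sigma)$ for every section $\sigma$ of a line bundle, and so $Z(M_{j^2},v)\ge Z(M_{j^2},w)$. We conclude by applying Lemma \ref{local global} to $w$.
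\end{proof}

\begin{prop}\label{localization}
Let $M=-K_X+f^*H$, where $H\in N^1(B)_\R$ and $H-(1+s)H_0$ is nef for some $s>0$. Then for every integer $j\ge1$,
\[ \log\Theta(f)-\frac{n+1}j+\log\gamma_j-\frac{n(1+j^2)}s\ \le\ e_1(M)-2n\ \le\ \log\Theta(f). \]
\end{prop}

\begin{proof}
By (\ref{tangent form}), every datum for $M$ satisfies
\begin{equation}\label{shrinker}
F+N-n=\sum_im_iA_X(v_i)+Q-\partial_{f^*H}\log Z.
\end{equation}

For the upper bound, take a single valuation $w$ centered in a closed fibre. By Lemma \ref{estimates} (2), the right hand side of (\ref{shrinker}) is at most $A_X(w)+\log Z(M,w)$, and $Z(M,w)\le Z(M_{s'},w)$ for large $s'$. Lemma \ref{local global} gives the bound.

For the lower bound, take a datum for $M$ with $Z=1$ and positive masses. Choose a datum for $M':=M_{j^2}$ with the same valuations and masses, and let $Q'$ be its value of $Q$. Since $M'-M=(1+j^2)f^*H_0-f^*H$, the inequality (\ref{BM0}) gives
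\[ Q-\partial_{f^*H}\log Z\ \ge\ Q'-(1+j^2)\,\partial_{f^*H_0}\log Z\ \ge\ Q'-\frac{n(1+j^2)}s. \]
The last step is Lemma \ref{estimates} (2), as $M-sf^*H_0$ is nef. By Lemma \ref{estimates} (1), $Q'\ge\sum m_i\log Z(M',v_i)$. We insert this in (\ref{shrinker}) and apply Lemma \ref{uniform} to each $v_i$.
\end{proof}

\subsection{Proof of the limit formulae}

\begin{proof}[Proof of Theorem \ref{limits}]
(1) We apply Proposition \ref{localization} with $f=\mathrm{id}$ and $H=L/\tau+K_X$. As $\tau\to0$ we can let $s\to\infty$, and afterwards $j\to\infty$.

(2) On $X^-$, the limit of the classes $L_t$ is the nef class $L_t+(\tau-t)K_{X^-}$. Since $L_t$ is ample, the base point free theorem shows that this class is $f_\tau^*H'$ with $H'$ ample on $B$. It also follows that $-K_{X^-}$ is $f_\tau$-ample. We have
\[ \frac{L_t}{\tau-t}=-K_{X^-}+f_\tau^*\frac{H'}{\tau-t}, \]
and Proposition \ref{localization} applies as in (1).

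(3) By \cite{BCHM}, $X_t$ is a fixed variety $X'$ for all $t\ge t_0$, with $K_{X'}$ nef and $(K_{X'}^n)=\vol(K_X)$. Put $M:=L_t/(\tau+t)$ and $\varepsilon:=(\tau+t_0)/(t-t_0)$. Then $M\to K_{X'}$, and $\varepsilon M-(K_{X'}-M)=L_{t_0}/(t-t_0)$ is ample. By (\ref{tangent form}) and Lemma \ref{estimates},
\[ e_{-1}(M)\ge-\log\frac{(M^n)}{n!}-\varepsilon n-n. \]
The trivial valuation alone gives
\[ e_{-1}(M)\le-\log\frac{(M^n)}{n!}-n\frac{(K_{X'}\cdot M^{n-1})}{(M^n)}. \]
Both bounds tend to $-n-\log(\vol(K_X)/n!)$, and we conclude by (\ref{dictionary}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{noncollapsing}]
Theorem \ref{main} (1) and Theorem \ref{limits} (2) give
\[ \mu(X_t,L_t,\tau-t)\le\log\Theta(f_\tau) \]
for every regular $t<\tau$. When $\tau$ is regular, $f_\tau$ is the identity of $X_\tau$. Taking $t=0$ proves the first two claims.

For the last claim, fix a regular $t<\tau$ and take $\tau'>\tau$ close to $\tau$. Then $X_{\tau'}=X^+$, so $\mu(X_t,L_t,\tau'-t)\le\log(\nvol(x,X^+)/n^n)$. The function $\kappa\mapsto e_\kappa(X_t,L_t)$ is finite and concave, hence continuous. We may therefore let $\tau'\searrow\tau$, and then $t\nearrow\tau$.
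\end{proof}

\section{Appendix: Toric illustration}

Let $(X,L)$ be toric with moment polytope $P$. The polytope $P_t$ of $L+tK_X$ is obtained by moving every facet inward at unit lattice speed. A toric test configuration is given by a convex function $q=\max_i(l_i-a_i)$ with $l_i$ linear. By \cite[Appendix]{Ino2}, its energy is
\[ F=\frac{\int_{\partial P}e^qd\sigma}{\int_Pe^q}=-\frac d{dt}\Big|_{t=0}\log\int_{P_t}e^q. \]
For linear $q$, this logarithm is concave in $t$ by Pr\'ekopa's theorem, so $F$ increases with $t$.

For a fixed convex $q$ this fails, already in dimension one. On $[-\rho,\rho]$, take $q(x)=c\max\{|x|-1,0\}$ with $c>1$. Then $F\to c$ as $\rho\to\infty$, while $F=1$ at $\rho=1$. So $F$ can decrease as the interval shrinks.

The construction of section 3 keeps the slopes $l_i$ and changes the constants $a_i$, so that each cell $\{q=l_i-a_i\}$ keeps its share of the measure $e^q$. When $t$ and the $a_i$ are interpolated linearly, each cell contains the Minkowski combination of the corresponding cells at the two ends. Pr\'ekopa's theorem then applies to one cell at a time. Lemma \ref{basic} (2) is the substitute for this inclusion on a general variety.

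\end{document}
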